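\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\Xan}{X^{\an}}
\newcommand{\KX}{\mathscr X}
\newcommand{\metr}{\|\ \|}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{art}[theo]{}
\newtheorem{ex}[theo]{Example}

\title[Local Constancy of Plurisubharmonic Envelopes]{Local Constancy of Plurisubharmonic Envelopes in Non-Archimedean Geometry}
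\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the semipositive envelope of a model metric on a smooth polarized variety over an arbitrary complete, non-trivially valued non-archimedean field. We prove that its potential is continuous and, moreover, constant on all balls of a fixed radius. The proof uses neither resolution of singularities nor multiplier or test ideals, and it extends to big line bundles outside the augmented base locus. We then determine the measures for which the solution of the Monge--Amp\`ere equation has the same property. They include all measures supported on a skeleton. Finally, an elliptic surface shows that already in dimension two such a solution need not factor through the retraction onto any skeleton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a polarized complex manifold $(X,L)$ of dimension $n$, the two basic objects of global pluripotential theory are much better than continuous. By Yau's theorem \cite{Yau}, the solution of the \emph{Monge--Amp\`ere equation}
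\begin{equation}\label{MA}
c_1(L,\metr)^{\wedge n}=\mu
\end{equation}
is smooth if $\mu$ is a smooth volume form. By a theorem of Berman \cite{Berman}, the semipositive envelope of a smooth metric is of class $C^{1,1}$. This paper proves a regularity theorem for both objects in non-archimedean geometry.

From now on, $K$ is a complete, non-trivially valued non-archimedean field, $X$ is a smooth projective variety over $K$, and $L$ is ample. The \emph{semipositive envelope} $P(\metr)$ of a bounded metric on $L^\an$ is the infimum of the semipositive model metrics lying above $\metr$.

For discretely valued fields of residue characteristic zero, Boucksom, Favre and Jonsson \cite{BFJ1} proved that envelopes of continuous metrics are continuous. They used this in \cite{BFJ2} to solve \eqref{MA} for measures supported on the skeleton of an SNC-model, under an algebraicity hypothesis which was removed in \cite{BGJKM}. Gubler, Jell, K\"unnemann and Martin \cite[Thms.~1.4, 1.5]{GJKM} obtained both results in equicharacteristic $p$, for varieties of geometric origin and assuming resolution of singularities. Fang, Gubler and K\"unnemann \cite{FGK} treated mixed characteristic, again assuming resolution. Recently, continuity of envelopes was extended to unibranch varieties by Wu \cite{Wu} over discretely or trivially valued fields of equicharacteristic zero, and by Fang, Han and Xia \cite{FHX} over algebraically closed trivially valued fields.

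On curves one knows more than continuity. For a measure on the skeleton of a strictly semistable model, the potential of the solution of \eqref{MA} factors through the retraction onto the skeleton \cite[\S1]{GJKM}. Question~2 in the appendix of \cite{GJKM} by Burgos and Sombra, due to Jonsson, asks whether this holds in general after refining the model. Boucksom and Jonsson \cite{BJgreen} gave a negative answer, starting from a threefold of Lesieutre. We will see that another finiteness property does hold in all dimensions.

Embed $X$ by a power of $L$. This gives a Fubini--Study metric $\metr_0$ on $L^\an$ and a chordal distance on $X(K')$ for every complete extension $K'/K$. We say that a function $u$ on $\Xan$ \emph{has radius $r\in(0,1)$} if
\[
u(x)=u(y)\quad\text{for all $K'/K$ and all $x,y\in X(K')$ with $\dist(x,y)\le r$.}
\]
If such an $r$ exists, we call $u$ and the metric $e^{-u}\metr_0$ \emph{uniformly locally constant}. This notion is independent of the embedding, and model metrics are uniformly locally constant. We write $\osc u=\sup u-\inf u$.

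\begin{theo}\label{main}
There are constants $b,c>0$ with the following property. If $u$ is a bounded function of radius $r$ on $\Xan$, then $P(e^{-u}\metr_0)=e^{-\varphi}\metr_0$ is a continuous semipositive metric, and $\varphi$ has radius $c\,r\,e^{-b\osc u}$. In particular, the envelope of a model metric is uniformly locally constant.
\end{theo}

Note that $u$ is not assumed to be continuous. By uniform approximation, envelopes of continuous metrics are continuous, so \cite[Thm.~1.4]{GJKM} holds without its hypotheses on the field, on the origin of $X$ and on resolution. The main point here is the statement about the radius.

In Theorem \ref{ample}, we prove the result for all closed $(1,1)$-forms with ample de Rham class. Theorems \ref{constancy} and \ref{continuity} also apply to a big line bundle on an arbitrary projective variety. They give local constancy and continuity at the smooth points outside the augmented base locus, as in Berman's theorem. We do not know whether local constancy holds at the singular points of a normal variety.

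The radius is estimated in Section \ref{sec3}. The idea of moving competitors by small automorphisms is that of Bedford and Taylor \cite{BT}. Berman \cite{Berman} implemented it with vector fields on the dual line bundle, and Ein, K\"uchle and Lazarsfeld \cite{EKL} differentiate sections in a related way. We replace flows by power series, which come from Tougeron's form of the implicit function theorem \cite{Tou} and exist in every characteristic. In Section \ref{sec4}, we deduce continuity from local constancy by an elementary argument.

Section \ref{sec5} deals with the Monge--Amp\`ere equation. Let $X_r$ be the set of $x\in\Xan$ such that, over every $K'$, the whole ball of radius $r$ around any lift of $x$ lies above $x$. For example, the Gauss point of a disc of radius $r'\in(r,1]$ in the unit disc belongs to $(\mathbb P^1)_r$.

\begin{theo}\label{mainMA}
For a positive Radon measure $\mu$ on $\Xan$ of mass $\deg_L(X)$, the following are equivalent:
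\begin{itemize}
\item[(i)] $\mu$ is supported in $X_r$ for some $r$.
\item[(ii)] Equation \eqref{MA} has a continuous semipositive solution which is uniformly locally constant.
\end{itemize}
These conditions hold if $K$ is discretely valued and $\mu$ is supported on the skeleton of an SNC-model.
\end{theo}

The solution is unique up to scaling by a theorem of Yuan and Zhang \cite{YZ}. We show that its potential has radius $c\,r^A$, with $c$ and $A$ independent of $\mu$ and $r$. The exponent $A$ cannot be bounded in terms of the dimension (Example \ref{hirzebruch}).

For surfaces, one might still hope to strengthen (ii) to a factorization through a skeleton. We rule this out in Section \ref{sec6}.

\begin{theo}\label{mainex}
Let $k$ be an algebraically closed field and $K=k((\varpi))$. There are a smooth projective surface $X$ over $K$, a projective SNC-model $\KX$, an ample line bundle $L$ with a nef model $\mathscr L$ on $\KX$, and a measure $\mu$ on the skeleton of $\KX$ with the following property. If $e^{-\varphi}\metr_{\mathscr L}$ is the solution of \eqref{MA}, then $\varphi\ne\varphi\circ p_{\KX'}$ for the retraction $p_{\KX'}$ of every SNC-model $\KX'$ dominating $\KX$.
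\end{theo}

\section*{Notations and conventions}

A variety is an integral separated scheme of finite type over a field. Extensions $K'/K$ are complete valued extensions, and we enlarge them whenever convenient. A function on the Berkovich space $\Xan$ is evaluated on $X(K')$ through the natural map $X(K')\to\Xan$. Vectors carry the maximum norm, and inequalities between vectors in $\R^l$ are meant componentwise.

For model functions, closed $(1,1)$-forms $\theta$ and $\theta$-psh model functions, we use the terminology of \cite[\S2]{GJKM}. A \emph{continuous $\theta$-psh function} is a uniform limit of $\theta$-psh model functions.

\section{Sections, distances, and envelopes}\label{sec2}

Let $X$ be a projective variety over $K$ of dimension $n\ge1$. To treat real classes and big line bundles together, we work with several very ample line bundles at once.

\begin{art}\label{cone}
Fix very ample line bundles $L_1,\dots,L_l$ and bases of their spaces of global sections. They embed $X$ into a product of projective spaces. The multihomogeneous coordinate ring $R=K[z]/I$ is a $\Z^l$-graded domain, and the coordinates $z$ come in $l$ blocks. Put $Y=\operatorname{Spec}R$. The open subset $Y^\circ$ on which no block vanishes is a $\mathbb G_m^l$-torsor over $X$. Let $Y_1\subset Y^\an$ be the compact set on which every block has norm one. A \emph{unit lift} of a point of $X$ is a lift to $Y_1$.

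A \emph{section of degree $d\in\Z^l$} is a global section $s$ of $\bigotimes L_i^{\otimes d_i}$, or equivalently a homogeneous regular function of degree $d$ on $Y^\circ$. We put $\|s\|(x)=|s(z)|$ for a unit lift $z$ of $x$. Let $\theta_i$ be the curvature form of the resulting semipositive model metric on $L_i$.

If $D$ exceeds all $d_i$ and a constant depending only on the embedding, then the products $sz^\alpha$ of degree $(D,\dots,D)$ are polynomials, and $\|s\|=\max_\alpha\|sz^\alpha\|$. We call $s$ \emph{integral} if, for some such $D$, these polynomials can be chosen in $K^\circ[z]$. Every section becomes integral after scaling.
\end{art}

\begin{art}\label{distance}
For $x,y\in X(K')$, let $\dist(x,y)$ be the least distance between unit lifts of $x$ and $y$. This is an ultrametric, namely the maximum of the $l$ chordal distances. A morphism of projective varieties is given by finitely many tuples of polynomials without a common zero, so it is Lipschitz, uniformly in $K'$. Hence other choices in \ref{cone} change $\dist$ by a bounded factor. For an integral section $s$, we have $\|s\|\le1$ and
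\begin{equation}\label{lip}
\dist(x,y)<\|s\|(x)\quad\Longrightarrow\quad\|s\|(y)=\|s\|(x).
\end{equation}

For $x\in\Xan$ and $r\in(0,1)$, let $B(x,r)\subset\Xan$ consist of the images of all points at distance at most $r$ from a lift of $x$. Any two extensions of $\mathscr H(x)$ embed into a common one. Therefore a single lift of $x$ suffices to compute $B(x,r)$, and these sets form a partition of $\Xan$. A function \emph{has radius $r$} if it is constant on each $B(x,r)$, and
\[
X_r=\{x\in\Xan\mid B(x,r)=\{x\}\}.
\]

Every model function is uniformly locally constant. Indeed, it is determined on a model carrying an ample extension of a power of $L_1$ \cite[Prop.~4.11]{GM}. It is thus a rational multiple of a difference of two functions $\log\max_i\|s_i\|$, where the $s_i$ have no common zero, and \eqref{lip} applies.
\end{art}

\begin{defi}\label{defenv}
Fix $a\in\R^l$ and put $\theta=\sum a_i\theta_i$. A section \emph{has weight $m\in\Z_{>0}$} if its degree is at most $ma$. For a bounded function $u$ on $\Xan$, the \emph{envelope} $P_\theta(u)$ is the pointwise supremum of all functions
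\begin{equation}\label{competitor}
\tfrac1m\log\|s\|+c\qquad(s\text{ of weight }m,\ c\in\R)
\end{equation}
which are bounded above by $u$.
\end{defi}

Thus for $s$ of weight $m$ and $\lambda>0$ we have
\begin{equation}\label{BW}
\|s\|\le\lambda e^{mu}\quad\Longrightarrow\quad\|s\|\le\lambda e^{mP_\theta(u)}.
\end{equation}

\begin{lemma}\label{agree}
If all $a_i$ are positive, then $P_\theta(u)$ is the supremum of the $\theta$-psh model functions $\varphi\le u$, as in \cite[Def.~2.8]{GJKM}. Every continuous $\theta$-psh function is then a uniform limit of finite maxima of functions \eqref{competitor}.
\end{lemma}

\begin{proof}
Let $s$ have weight $m$ and degree $d$. Multiplying by monomials, we can write $\|s\|$ as a maximum of norms of sections of degree $d^+=\max(d,0)\le ma$. So the maximum of \eqref{competitor} with a constant is a Fubini--Study potential for the form $\frac1m\sum d_i^+\theta_i\le\theta$. In particular, it is continuous and $\theta$-psh.

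Conversely, let $\varphi$ be a $\theta$-psh model function and $\kappa\in\Q\cap(0,1)$. Choose $a'\in\Q^l$ with $\kappa a'\le a\le a'$. Then $\varphi$ is psh for $\sum a_i'\theta_i$. By \cite[Thm.~7.8]{BE}, it is a uniform limit of functions $\max_j(\frac1m\log\|s_j\|+c_j)$ with $s_j$ of degree $ma'$ and $m$ sufficiently divisible. These sections have weight $m/\kappa$, so $\kappa\varphi$ is a uniform limit of finite maxima of functions \eqref{competitor}. Letting $\kappa\to1$ proves both claims.
\end{proof}

\begin{art}\label{cases}
Let $U\subset X$ be the open set of smooth points at which, for some $m\geq 1$, some section of degree at most $ma-(1,\dots,1)$ does not vanish. We have two situations in mind.

(a) Let $X$ be smooth and let $\theta'$ be a closed $(1,1)$-form with ample de Rham class. Ampleness is an open condition, so $\theta'$ is a positive real combination of curvature forms of model metrics on very ample line bundles. For suitable $L_i$ we get $\theta'=\theta+dd^cg$, where all $a_i$ are positive and $g$ is a real combination of model functions. In this case $U=X$.

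In an ample class, allowing real coefficients in psh model functions does not change their uniform closure, as one sees by perturbing towards an ample model. Hence $\varphi\mapsto\varphi+g$ identifies the continuous $\theta'$-psh and $\theta$-psh functions, and $P_{\theta'}(u)=P_\theta(u+g)-g$. Since $g$ is uniformly locally constant, all our statements reduce to the case $\theta'=\theta$, at the cost of changing constants.

(b) Let $L$ be a big line bundle. Write $L=L_1\otimes L_2^{-1}$ and take $a=(1,-1)$. Then $P_\theta(u)$ is the usual equilibrium potential, defined by the sections of the powers of $L$. The set $U$ is the complement of the augmented base locus of $L$ in the smooth locus of $X$.
\end{art}

\section{Local constancy of the envelope}\label{sec3}

We keep the notation of Section \ref{sec2}. We first construct a family of small displacements which is defined on all of $Y_1$ and is locally transitive near a given smooth point.

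\begin{lemma}\label{flow}
Let $x_0$ be a smooth point of $X$. There are a splitting $z=(z',z'')$ with $n+l$ coordinates in $z'$, a homogeneous $\delta\in K^\circ[z]$ which does not vanish at $x_0$, and a vector $w$ of power series in $K^\circ[z][[t_1,\dots,t_{n+l}]]$ with $w(z,0)=0$, such that
\[
\Phi(z,t)=\bigl(z'+\delta(z)^2t,\ z''+\delta(z)w(z,t)\bigr)
\]
has the following properties.
\begin{itemize}
\item[(i)] Substitution of $\Phi$ induces a homomorphism $R\to R[[t]]$. It preserves degrees if we put $\deg t_i=\deg z'_i-2\deg\delta$.
\item[(ii)] If $z\in Y_1(K')$ and $|t|<1$, then $|w(z,t)|\le|t|$ and $\Phi(z,t)\in Y_1(K')$.
\item[(iii)] If $y,z\in Y_1(K')$ satisfy $|y'-z'|<|\delta(z)|^2$ and $|y''-z''|<|\delta(z)|$, then $y=\Phi(z,t)$ for $t=(y'-z')/\delta(z)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The Jacobian criterion gives a splitting of the coordinates and a vector $f$ of homogeneous elements of $I\cap K^\circ[z]$ with two properties above $x_0$: its entries generate $I$ locally, and $J=\partial f/\partial z''$ is an invertible square matrix. The ideal $((f):I)$ is homogeneous. So there is a homogeneous $g\in K^\circ[z]$ which does not vanish at $x_0$ and satisfies $gI\subset(f)$. Put $\delta=g\det J$ and $J'=\partial f/\partial z'$. Taylor expansion gives
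\begin{equation}\label{taylorf}
f(z'+\delta^2t,z''+\delta w)-f(z)=\delta Jw+\delta^2\bigl(J't+Q(z,t,w)\bigr),
\end{equation}
where the entries of $Q$ lie in $(t,w)^2K^\circ[z,t,w]$. The right hand side vanishes if
\begin{equation}\label{fixed}
w=-g\operatorname{adj}(J)\bigl(J't+Q(z,t,w)\bigr).
\end{equation}
By $t$-adic iteration, \eqref{fixed} has a solution $w$ in $K^\circ[z][[t]]$ with $w(z,0)=0$. For this $w$ we have $f(\Phi)=f$.

If $h\in I$, then $g(\Phi)h(\Phi)=0$ in the domain $R[[t]]$. The constant term of $g(\Phi)$ is $g\ne0$, so $h(\Phi)=0$. This gives the homomorphism in (i). Since $\det J\ne0$, the series $\Phi$ is determined by its first component and by the conditions $f(\Phi)=f$ and $\Phi(z,0)=z$. These are homogeneous, so $\Phi$ preserves degrees. Property (ii) follows from (i) and the integrality of the coefficients.

In (iii) we have $f(y)=f(z)=0$ and $\delta(z)\ne0$. By \eqref{taylorf}, the vector $(y''-z'')/\delta(z)$ solves \eqref{fixed} for the given $z$ and $t$. On the set $|w|<1$, the right hand side of \eqref{fixed} strictly decreases distances. So the solution there is unique and equals $w(z,t)$.
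\end{proof}

\begin{art}\label{taylor}
The homomorphism in (i) is the identity modulo $t$. It therefore extends to localizations of $R$, and hence to regular functions on $Y^\circ$. For such a function write
\[
s\circ\Phi=\sum_\nu s_\nu t^\nu .
\]
If $s$ is a section of degree $d$, then $s_0=s$ and $s_\nu$ is a section of degree at most $d+2|\nu|\deg\delta$, where $|\nu|=\sum\nu_i$.

Given $z\in Y_1(K')$, we may write $s$ as a polynomial divided by a monomial of absolute value one at $z$. Hence the series converges to $s(\Phi(z,t))$ for $|t|<1$. For $r<1$ we obtain
\begin{equation}\label{cauchy}
\sup_{|t|\le r}|s(\Phi(z,t))|=\max_\nu|s_\nu(z)|\,r^{|\nu|},
\end{equation}
where $t$ ranges over all extensions of $K'$.
\end{art}

\begin{theo}\label{constancy}
There are $b>0$ and a continuous function $\eta\colon\Xan\to[0,1]$, positive on $U^\an$, with the following property. If $u$ is bounded and has radius $r$, then $P_\theta(u)(x)=P_\theta(u)(y)$ for all $x,y\in X(K')$ with
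\[
\dist(x,y)\le r\,e^{-b\osc u}\,\eta(x).
\]
\end{theo}

\begin{proof}
Let $x_0\in U$, and take $\delta$ and $\Phi$ from Lemma \ref{flow}. Choose an integral section $\sigma$ of degree at most $m_0a-(1,\dots,1)$ which does not vanish at $x_0$. Let $q\ge1$ be an integer with $2\deg\delta\le(q,\dots,q)$, and put $b=qm_0$. We may assume $0\le u\le M=\osc u$. Write $\psi=P_\theta(u)$, so that $\psi\le M$.

Let $s$ be a section of weight $m$ with $\|s\|\le\lambda e^{mu}$. We have $|\Phi(z,t)-z|\le|t|$, and $u$ has radius $r$. So \eqref{cauchy} gives $\|s_\nu\|\le\lambda r^{-|\nu|}e^{mu}$ on all of $\Xan$. The section $s_\nu\sigma^{q|\nu|}$ has weight $m+b|\nu|$. As $u\ge0$ and $\|\sigma\|\le1$, it satisfies
\[
\|s_\nu\sigma^{q|\nu|}\|\le\lambda r^{-|\nu|}e^{(m+b|\nu|)u}.
\]
By \eqref{BW}, we may replace $u$ by $\psi$ in this inequality. Using $\psi\le M$, we find
\begin{equation}\label{key}
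\|s_\nu\|(x)\,r_x^{|\nu|}\le\lambda e^{m\psi(x)},\qquad\text{where}\quad r_x=r\,e^{-bM}\|\sigma\|(x)^q .
\end{equation}

Now suppose $0<\dist(x,y)\le r_x\|\delta\|(x)^2$, and let $z$ be a unit lift of $x$. By Lemma \ref{flow}(iii), $y$ has a unit lift $\Phi(z,t)$ with $|t|\le r_x$. Then \eqref{key} yields $\|s\|(y)\le\lambda e^{m\psi(x)}$. Taking the supremum over $s$ and $\lambda$, we get $\psi(y)\le\psi(x)$. By \eqref{lip}, $\|\delta\|$ and $\|\sigma\|$ take the same values at $x$ and $y$. We may therefore exchange the two points, and $\psi(x)=\psi(y)$.

Finitely many of the sets $\{\delta\sigma\ne0\}$ cover $U$. Take the largest of the corresponding constants $b$, and let $\eta$ be the maximum of the functions $\|\delta^2\sigma^q\|$.
\end{proof}

\section{Continuity of the envelope}\label{sec4}

The sets $B(x,r)$ need not be open in $\Xan$, so continuity requires a further argument. We show that envelopes are automatically upper semicontinuous at the images of Gauss points of balls. In affine space, this follows from an expansion in the spirit of MacLane's key polynomials \cite{Mac}.

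\begin{lemma}\label{polydisc}
Let $\xi\in(\mathbb A^h_K)^\an$ be the image of the Gauss point of a closed polydisc of radius $r>0$ with center in $(K')^h$. For every $\varepsilon>0$ there is a neighborhood $W$ of $\xi$ such that
\[
\sup_W|f|\le e^{\varepsilon\deg f}|f(\xi)|\qquad\text{for all non-zero }f\in K[T_1,\dots,T_h].
\]
\end{lemma}

\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. Put $T=T_h$, and let $\bar\xi$ be the image of $\xi$ in the space of the first $h-1$ coordinates. It defines an absolute value on $F=K(T_1,\dots,T_{h-1})$. Let $H$ be the completion of $F$, and let $\Omega$ be a completed algebraic closure of $H$.

\emph{Step 1: Approximation by a disc.} Embed $\Omega$ into a valued extension of $K'(T_1,\dots,T_{h-1})$, equipped with the given Gauss norm. The Gauss norm of radius $r$ in the last variable then restricts to a multiplicative norm $|\ |_\xi$ on $\Omega[T]$ which extends $\xi$. It satisfies
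\[
r_0=\inf_{\beta\in\Omega}|T-\beta|_\xi\ge r>0.
\]
Choose $\alpha$ algebraic over $H$ and $r_1\in|\Omega^\times|$ with $|T-\alpha|_\xi<r_1<e^\varepsilon r_0$. Let $D$ be the closed disc with center $\alpha$ and radius $r_1$. For $\beta\in\Omega$ we have
\[
\sup_D|T-\beta|=\max(r_1,|\alpha-\beta|)\le e^\varepsilon|T-\beta|_\xi.
\]
Factoring into linear terms, we get $\sup_D|f|\le e^{\varepsilon\deg_Tf}|f|_\xi$ for $f\in H[T]$.

\emph{Step 2: Expansion.} Let $Q\in H[T]$ be the minimal polynomial of $\alpha$, of degree $q$, and put $c=\sup_D|Q|$. Then $|Q|_\xi<c$. By Galois symmetry, $|Q(\beta)|$ is a strictly increasing function of the distance from $\beta$ to the set of roots of $Q$. Hence $A=\{|Q|\le c\}$ is, over $\Omega$, the union of the conjugates of $D$. A small change of the non-leading coefficients of $Q$ preserves both $A$ and the inequality $|Q|_\xi<c$. So we may assume $Q\in F[T]$.

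The affinoid algebra of $A$ is reduced, and it is free over $H\{c^{-1}Q\}$ with basis $1,\dots,T^{q-1}$. Its supremum norm is equivalent to its Banach norm \cite[6.2.4/1]{BGR}. Write $f\in K[T_1,\dots,T_h]$, of degree $d$, as $\sum_{i<q,\,j}f_{ij}T^iQ^j$ with $f_{ij}\in F$. Then
\begin{equation}\label{expansion}
\max_{i,j}|f_{ij}(\bar\xi)|\,c^j\le C\sup_A|f|=C\sup_D|f|\le Ce^{\varepsilon d}|f(\xi)|,
\end{equation}
with $C$ independent of $f$.

\emph{Step 3: Induction.} Let $g$ be a common denominator of the coefficients of $Q$. In the basis $T^iQ^j$, the matrix entries of multiplication by $T$ are $0$, $1$ and the negatives of these coefficients. Hence the $g^df_{ij}$ are polynomials of degree at most $C_1d$, with $C_1$ independent of $f$. By the induction hypothesis and the continuity of $|g|$, there is a neighborhood $\overline W$ of $\bar\xi$, independent of $f$, on which $g\ne0$ and $|f_{ij}|\le e^{\varepsilon d}|f_{ij}(\bar\xi)|$.

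Let $W$ be the set of points above $\overline W$ with $|Q|<c$ and $|T|<1+|T|_\xi$. This is a neighborhood of $\xi$, and \eqref{expansion} gives $\sup_W|f|\le C_2e^{2\varepsilon d}|f(\xi)|$. Applying this to the powers of $f$ removes the constant $C_2$.
\end{proof}

\begin{art}\label{rho}
Fix $\delta$ and $\Phi$ as in Lemma \ref{flow}, and let $r\in(0,1)$. For $z\in Y_1(K')$, let $t$ be \emph{generic of radius $r$}, by which we mean that $t$ lies above the Gauss point of the polydisc $|t|\le r$ over $K'$. Let $\rho_r(z)\in Y_1$ be the image of $\Phi(z,t)$. For $s\in R$, and also for sections $s$, we have
\begin{equation}\label{rhoformula}
|s(\rho_r(z))|=\max_\nu|s_\nu(z)|\,r^{|\nu|}.
\end{equation}
So $\rho_r$ is a well defined map $Y_1\to Y_1$. For $s\in R$ the $|s_\nu|$ are uniformly bounded on $Y_1$, and hence $\rho_r$ is continuous. Since the $s_\nu$ are homogeneous when $s$ is, $\rho_r$ descends to a continuous map $\Xan\to\Xan$. It satisfies
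\begin{equation}\label{rhoprop}
\rho_r(x)\in B(x,r)\qquad\text{and}\qquad\|s\|\le\|s\|\circ\rho_r\quad\text{for all sections }s.
\end{equation}
\end{art}

\begin{prop}\label{usc}
Assume $U\ne\emptyset$. Let $u$ be any bounded function, and let $\psi$ be the pull-back of $P_\theta(u)$ to $Y_1$. If $z\in Y_1$ and $\delta(z)\ne0$, then $\psi$ is upper semicontinuous at $\zeta=\rho_r(z)$.
\end{prop}

\begin{proof}
The coordinates $z'$ map $\zeta$ to a point $\xi$ as in Lemma \ref{polydisc}, for the radius $r|\delta(z)|^2$. In particular, $\xi$ is an absolute value on $F=K(z')$. Since $\dim Y=n+l$, the extension $K(Y)/F$ is finite and $\zeta$ is an absolute value on $K(Y)$. As $U\ne\emptyset$, it follows that $\psi(\zeta)$ is finite. Let $\zeta=\zeta_1,\dots,\zeta_p$ be the extensions of $\xi$ to $K(Y)$.

Let $s\ne0$ be a section of weight $m$ and degree $d$ with $\|s\|\le\lambda e^{mu}$. All constants and choices below are independent of $s$, $m$ and $\lambda$. We have $d\le ma$ and $\sum d_i(L_i\cdot L_1^{n-1})\ge0$, so $|d_i|\le Cm$. This has two consequences. First, $|s(\zeta_i)|\le\lambda C_1^m$ for all $i$. Second, by \ref{cone} there is a finite-dimensional $K$-subspace $E\subset K(Y)$ such that $s$ is a sum of products of $m$ elements of $E$.

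Put $B=\lambda e^{m\psi(\zeta)}$, so that $|s(\zeta)|\le B$ by \eqref{BW}. By weak approximation, there is $h\in K(Y)$ with $|h(\zeta)|=1$ and $C_1|h(\zeta_i)|\le e^{\psi(\zeta)}$ for $i>1$. Then $G=sh^m$ satisfies $|G(\zeta_i)|\le B$ for all $i$. Let $T^e+\sum_j\alpha_jT^{e-j}$ be the characteristic polynomial of $G$ over $F$. Its roots are the conjugates of $G$, so $|\alpha_j(\xi)|\le B^j$.

Fix a basis of $K(Y)/F$. There are $g\in K[z']\setminus\{0\}$ and $D$ such that the matrices of the elements of $ghE$ have polynomial entries of degree at most $D$. Thus $g^{mj}\alpha_j$ is a polynomial of degree at most $Dmj$. Given $\varepsilon>0$, Lemma \ref{polydisc} provides a neighborhood $W$ of $\xi$ on which $g\ne0$ and $|\alpha_j|\le(e^{\varepsilon m}B)^j$.

Choose a neighborhood $W'$ of $\zeta$ in $Y_1$ above $W$ on which $h$ is regular and $|h|>e^{-\varepsilon}$. The characteristic equation gives $|G|\le e^{\varepsilon m}B$ on $W'$, and hence $|s|\le\lambda e^{m(\psi(\zeta)+2\varepsilon)}$ there. This proves $\psi\le\psi(\zeta)+2\varepsilon$ on $W'$.
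\end{proof}

\begin{theo}\label{continuity}
If $u$ is bounded and uniformly locally constant, or if $u$ is continuous, then $P_\theta(u)$ is finite and continuous on $U^\an$.
\end{theo}

\begin{proof}
Model functions are dense in $C^0(\Xan)$ and $P_\theta$ is $1$-Lipschitz, so it suffices to treat the first case. The pull-back $\psi$ of $P_\theta(u)$ to $Y_1$ is lower semicontinuous, and it is finite above $U^\an$. Let $z\in Y_1$ lie above $U^\an$, and choose $\Phi$ with $\delta(z)\ne0$. For small $r$, Theorem \ref{constancy} gives $\psi=\psi\circ\rho_r$ near $z$. By Proposition \ref{usc}, $\psi$ is upper semicontinuous at $z$. The claim follows because $Y_1\to\Xan$ is a continuous surjection of compact Hausdorff spaces.
\end{proof}

The next result contains Theorem \ref{main}.

\begin{theo}\label{ample}
Let $X$ be smooth, and let $\theta$ be any closed $(1,1)$-form with ample de Rham class. There are $b>0$ and $c\in(0,1)$ such that, for every bounded function $u$ of radius $r$, the envelope $P_\theta(u)$ is a continuous $\theta$-psh function of radius $c\,r\,e^{-b\osc u}$. For every continuous $u$, the envelope is continuous and $\theta$-psh.
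\end{theo}

\begin{proof}
By \ref{cases}(a), we may apply Theorems \ref{constancy} and \ref{continuity} with $U=X$. Then $\eta$ has a positive lower bound. By Lemma \ref{agree}, $P_\theta(u)$ is the supremum of a directed family of $\theta$-psh model functions. The convergence is uniform by Dini's theorem.
\end{proof}

\section{The Monge--Amp\`ere equation}\label{sec5}

In this section, $X$ is smooth and $\theta$ has ample de Rham class. By \ref{cases}(a), we may assume $\theta=\sum a_i\theta_i$ with all $a_i>0$. Let $\mathcal P$ be the set of continuous $\theta$-psh functions. We write $\theta_\varphi=\theta+dd^c\varphi$, $\MA(\varphi)=\theta_\varphi^n$ and $V=\{\theta\}^n$.

\begin{art}\label{facts}
We need the following known facts.

(a) Mixed Monge--Amp\`ere measures of functions in $\mathcal P$ are positive of mass $V$, continuous under uniform convergence, and compatible with extension of $K$. If $\Theta$ is a product of $n-1$ forms $\theta_\varphi$, then $(v,v')\mapsto-\int v\,dd^cv'\wedge\Theta$ is symmetric and positive semidefinite on the span of $\mathcal P$. The energy $E\colon\mathcal P\to\R$, normalized by $E(0)=0$, is increasing and concave, and
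\begin{equation}\label{energy}
E(\psi)-E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\varphi)\,\theta_\psi^j\wedge\theta_\varphi^{n-j}\le\int(\psi-\varphi)\MA(\varphi).
\end{equation}
See \cite[\S1]{BGM}, \cite[\S1]{BJsyn} and \cite[Thm.~2.1]{YZ}.

(b) Since $X$ is irreducible, there is $C$ with $\int\varphi\,\MA(0)\ge-C$ for all $\varphi\in\mathcal P$ with $\sup\varphi=0$. This is the submean value property of \cite[\S1]{BJsyn}.

(c) For continuous $u$ we have the orthogonality property
\[
\int(u-P_\theta(u))\MA(P_\theta(u))=0.
\]
For rational $a$ this is \cite[Thm.~B]{BGM}, whose hypothesis is the continuity of envelopes proved above. The real case follows by approximating $a$, using \cite[Prop.~2.9(vi)]{GJKM}.

By (c) and \eqref{energy}, we have $E(P_\theta(v))-E(P_\theta(u))\le\int(v-u)\MA(P_\theta(u))$ for continuous $u,v$. Applying this also with $u$ and $v$ exchanged, we get
\begin{equation}\label{diff}
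\frac{d}{dt}\Big|_{t=0}E(P_\theta(\varphi+tf))=\int f\,\MA(\varphi)\qquad(\varphi\in\mathcal P,\ f\in C^0(\Xan)).
\end{equation}
\end{art}

\begin{lemma}\label{estimates}
\textup{(i)} There is $C$ such that $\sup_{B(x,r)}\varphi\ge\sup\varphi-C(1+|\log r|)$ for all $\varphi\in\mathcal P$, $x\in\Xan$ and $r\in(0,1)$.

\textup{(ii)} Given $r$ and $M$, there is $C'$ such that
\[
\sup(\psi-\varphi)\le C'\bigl(E(\psi)-E(\varphi)\bigr)^{1/2^n}
\]
whenever $\varphi,\psi\in\mathcal P$ have radius $r$ and $-M\le\varphi\le\psi\le0$.
\end{lemma}

\begin{proof}
Lift $x$ to $X(K')$, where $K'$ is algebraically closed with value group $\R_{>0}$. In the projective space of $L_1$, make an integral change of coordinates so that $x=(1:0:\dots:0)$. By \ref{distance}, there is a constant $c\in(0,1)$ such that the set $D=\{|y_i|\le cr|y_0|\text{ for }i>0\}$ of $X_{K'}^\an$ maps into $B(x,r)$. Choose $\pi\in K'$ with $|\pi|=cr$ and put
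\[
w=a_1\log\frac{\max(|\pi y_0|,|y_1|,|y_2|,\dots)}{\max(|y_0|,|y_1|,|y_2|,\dots)}.
\]
This function is continuous and $\theta$-psh on $X_{K'}^\an$, and $|w|\le a_1|\log(cr)|$.

Consider the model obtained as the closure of $X_{K'}$ in the coordinates $(\pi y_0:y_1:\dots)$. Some component of its special fiber contains the reduction of $x$. Points reducing to the generic point of this component lie in $D$. The component has degree at least one, so
\begin{equation}\label{mass}
\MA(w)(D)\ge a_1^n.
\end{equation}

For (i), assume $\sup\varphi=0$. Integration by parts and \eqref{mass} give
\[
a_1^n\sup_{B(x,r)}\varphi\ge\int\varphi\,\MA(w)\ge\int\varphi\,\MA(0)-2nV\sup|w|.
\]
We conclude by \ref{facts}(b).

For (ii), we iterate the Cauchy--Schwarz inequality as in B\l ocki \cite{Blo}. Put $v=\psi-\varphi\ge0$, $I_j=\int v\,\theta_w^j\wedge\theta_\varphi^{n-j}$ and $\Theta=\theta_w^j\wedge\theta_\varphi^{n-j-1}$. We have $-\int v\,dd^cv\wedge\Theta=\int v\,(\theta_\varphi-\theta_\psi)\wedge\Theta\le I_j$. Therefore
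\[
I_{j+1}-I_j=\int v\,dd^c(w-\varphi)\wedge\Theta\le\bigl(2V\sup|w-\varphi|\bigr)^{1/2}I_j^{1/2}.
\]
Since $I_j\le MV$, it follows that $I_{j+1}\le C_1I_j^{1/2}$ with $C_1$ depending only on $r$ and $M$. Finally, $I_0\le(n+1)(E(\psi)-E(\varphi))$ by \eqref{energy}, and $I_n\ge a_1^nv(x)$ by \eqref{mass}, because $v$ is constant on $D$.
\end{proof}

Fix finitely many pairs $(\delta,\Phi)$ as in Lemma \ref{flow} and $c_0>0$ such that $\max_\delta\|\delta\|^2>c_0$ on $\Xan$.

\begin{lemma}\label{fixedpoints}
If $\rho_r(x)=x$ for each of these pairs, then $x\in X_{c_0r}$.
\end{lemma}

\begin{proof}
Choose a pair with $\|\delta\|(x)^2>c_0$. Let $z$ be a unit lift of $x$, and let $t$ be generic of radius $r$. Then $\Phi(z,t)$ is again a unit lift of $x$. By Lemma \ref{flow}(ii) and (iii), every point of $Y_1$ at distance at most $c_0r$ from it has the form $\Phi(z,\tilde t)$ with $|\tilde t-t|<r$. Such a $\tilde t$ is also generic of radius $r$, so this point lies above $\rho_r(x)=x$.
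\end{proof}

\begin{theo}\label{MAtheo}
There are constants $c\in(0,1)$ and $A\ge1$ such that the following holds for all $r\in(0,1)$.
\begin{itemize}
\item[(i)] If $\mu$ is a positive Radon measure of mass $V$ with $\supp\mu\subset X_r$, then $\mu=\MA(\psi)$ for some $\psi\in\mathcal P$ of radius $c\,r^A$.
\item[(ii)] If $\psi\in\mathcal P$ has radius $r$, then $\supp\MA(\psi)\subset X_{cr}$.
\end{itemize}
\end{theo}

\begin{proof}
For (i), we follow the variational method of \cite{BFJ2}. The functional $F(\varphi)=E(\varphi)-\int\varphi\,d\mu$ on $\mathcal P$ is concave and invariant under adding constants.

\emph{Step 1: Reduction to a fixed radius.} Let $\varphi\in\mathcal P$ with $\sup\varphi=0$, and put $u(x)=\sup_{B(x,r)}\varphi$. Then $u$ has radius $r$, and Lemma \ref{estimates}(i) gives $-M\le u\le0$ with $M=C(1+|\log r|)$. By Theorem \ref{ample}, $P_\theta(u)$ has radius $r'=c\,r^A$ for suitable constants $c$ and $A$. So it belongs to the convex set
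\[
\mathcal K=\{\psi\in\mathcal P\mid-M\le\psi\le0,\ \psi\text{ has radius }r'\}.
\]
We have $\varphi\le P_\theta(u)\le u$, with equality on $X_r$. Hence $F(P_\theta(u))\ge F(\varphi)$, and $\sup_{\mathcal P}F=\sup_{\mathcal K}F<\infty$.

\emph{Step 2: Existence of a maximizer.} Let $(\varphi_j)$ be a maximizing sequence in $\mathcal K$. It is bounded in $L^2(\mu)$. By Mazur's lemma and the concavity of $F$, we may assume that it converges $\mu$-almost everywhere. The function $\psi_i=\sup_{j\ge i}\varphi_j$ has radius $r'$ and equals its own envelope. So $\psi_i\in\mathcal K$ by Theorem \ref{ample}.

Since $E(\psi_i)\ge E(\varphi_i)$ and $\int(\psi_i-\varphi_i)\,d\mu\to0$, the decreasing sequence $(\psi_i)$ is maximizing. The numbers $E(\psi_i)$ decrease to a finite limit. By Lemma \ref{estimates}(ii), $(\psi_i)$ converges uniformly. Its limit $\psi\in\mathcal K$ maximizes $F$ on $\mathcal P$.

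\emph{Step 3: The equation.} For continuous $f$ and $t\in\R$ we have
\[
E(P_\theta(\psi+tf))-\int(\psi+tf)\,d\mu\le F(P_\theta(\psi+tf))\le F(\psi),
\]
with equality at $t=0$. By \eqref{diff}, $\MA(\psi)=\mu$. This proves (i).

For (ii), suppose $\rho_r(x)\ne x$ for one of the fixed pairs. Choose a neighborhood $W$ of $x$ with $\rho_r(W)\cap W=\emptyset$, and a continuous $f\ge0$ with support in $W$ and $f(x)>0$. If $\chi\in\mathcal P$ and $\chi\le\psi+f$, then \eqref{rhoprop} and Lemma \ref{agree} give
\[
\chi\le\chi\circ\rho_r\le\psi\circ\rho_r=\psi\quad\text{on }W.
\]
Hence $P_\theta(\psi+f)=\psi$. By orthogonality, $\int f\,\MA(\psi)=0$, so $x\notin\supp\MA(\psi)$. Now Lemma \ref{fixedpoints} yields the claim, after decreasing $c$.
\end{proof}

Suppose that $K$ is discretely valued and $\KX$ is an SNC-model, with skeleton $\Delta_\KX$ and retraction $p_\KX$. Recall from \cite[\S3]{BFJ1} and \cite[\S3.1]{MN} that
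\begin{equation}\label{retraction}
\|s\|_{\mathscr L}\le\|s\|_{\mathscr L}\circ p_\KX
\end{equation}
for every line bundle $\mathscr L$ on $\KX$ and every section $s$ of $\mathscr L|_X$. The following result completes the proof of Theorem \ref{mainMA}.

\begin{prop}
The skeleton $\Delta_\KX$ is contained in $X_r$ for some $r$.
\end{prop}

\begin{proof}
The point $p_\KX(x)$ is determined by the values at $x$ of finitely many model functions, namely those defined by the ideals of the closed strata of the special fiber. Extend each $L_i$ to the regular scheme $\KX$. The resulting metric differs from $\metr$ by a model function. Choose $r$ such that all these model functions have radius $r$.

For $x\in\Delta_\KX$ we then have $p_\KX(\rho_r(x))=x$. By \eqref{retraction}, $\|s\|(\rho_r(x))\le\|s\|(x)$ for all sections $s$. The reverse inequality is in \eqref{rhoprop}. Hence $\rho_r(x)=x$, and Lemma \ref{fixedpoints} applies.
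\end{proof}

\begin{ex}\label{hirzebruch}
Let $h\ge1$ be an integer. Consider the Hirzebruch surface polarized by the polygon with vertices $(\pm1,0)$ and $(\pm(h+1),1)$, with torus coordinates $z_1,z_2$. For $r\in|K^\times|$ with $r<1$, put
\[
\psi=\log\frac{\max\bigl(|z_1|^{\pm1},\,|z_1|^{\pm(h+1)}|z_2|,\,r^{-1},\,r^{-1-h}|z_2|\bigr)}{\max\bigl(|z_1|^{\pm1},\,|z_1|^{\pm(h+1)}|z_2|\bigr)}.
\]
This is the potential of a semipositive toric metric with respect to the canonical one. The numerator subdivides the polygon into its left and right halves. By \cite[Thm.~4.7.4]{BPS}, $\MA(\psi)$ is supported at the two toric points with $|z_1|=r^{\pm1}$ and $|z_2|=r^h$.

In the charts $(z_1^{\pm1},z_2z_1^{\mp h})$, these are Gauss points of polyradius $(r,1)$. So they lie in $X_{r'}$ for all $r'<r$. On the set $|z_1|=1$, $|z_2|\le1$, however, $\psi=\log\max(r^{-1},r^{-1-h}|z_2|)$. Thus $\psi$ has no radius larger than $r^h$, and necessarily $A\ge h$ in Theorem \ref{MAtheo}.
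\end{ex}

\section{The skeleton and the retraction for an elliptic surface}\label{sec6}

We now prove Theorem \ref{mainex}. The example rests on the toroidal geometry of the universal elliptic curve, which Burgos, Kramer and K\"uhn \cite{BKK} studied in connection with Jacobi forms.

\begin{art}\label{elliptic}
Choose $N\in\{3,4\}$ invertible in $k$. Let $\pi\colon S\to\mathbb P^1_k$ be the universal generalized elliptic curve with full level $N$ structure \cite{DR}, and let $O$ be its zero section. The singular fibers lie over the reduced divisor $C$ of cusps and are $N$-gons. So $D=\pi^*C$ has simple normal crossings. We have $K_S=\pi^*(K_{\mathbb P^1}+\omega)$ with $\deg\omega>0$.

The letters $j,\ell$ denote primes which are invertible in $k$. Let $T_\ell$ be the closure of the non-zero $\ell$-torsion of the generic fiber. Then $T_\ell-(\ell^2-1)O$ is linearly equivalent to a vertical divisor. As all fibers are linearly equivalent, this divisor can be taken with support in $D$.

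Add to $O$ a $\Q$-divisor supported in $D$ so as to get positive degree on all components of $D$, and then add a large multiple of $D$. After clearing denominators, we obtain a very ample effective divisor $G$ with support $O\cup D$. Put $L=\mathcal O(G)$. Trading a small multiple of $O$ for $T_\ell$ gives effective $\Q$-divisors $G_\ell\sim_\Q G$ with support $O\cup T_\ell\cup D$.

Let $\Gamma_\ell$ be the normalization of an irreducible component of $T_\ell$, and let $\Sigma_\ell\subset\Gamma_\ell$ be the finite non-empty set of points above $D$. For $P\in\Sigma_\ell$, let $v_P$ be the monomial valuation of $(S,D)$ with $v_P(D_i)=\ord_P(D_i|_{\Gamma_\ell})$ for all components $D_i$ of $D$.
\end{art}

\begin{lemma}\label{torsion}
The number $e_{j\ell}=\deg(L|_{\Gamma_\ell})-\sum_{P\in\Sigma_\ell}v_P(G_j)$ is zero for $j\ne\ell$ and negative for $j=\ell$.
\end{lemma}

\begin{proof}
Formally along a singular fiber, $S$ is the quotient of a toric surface with characters $z,q$ by $z\mapsto q^Nz$. The $\ell$-torsion is the image of the curves $z^\ell=q^{Ni}$, $i\in\Z$, which are unions of translates of one-dimensional subtori. Suppose that the fan contains the direction of such a translate. Then its closure is smooth and transversal to the boundary, and it shares no boundary point with any other translate.

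Over the smooth fibers, torsion of order invertible in $k$ is \'etale. Hence, by repeatedly blowing up nodes of the boundary, we obtain $(S',D')\to(S,D)$ on which the strict transform of $O\cup T_j\cup T_\ell$ is smooth and meets the reduced boundary $D'$ transversally in smooth points. We view $\Gamma_\ell$ as a connected component of this strict transform.

The valuation $v_P$ is the order of vanishing along the component of $D'$ through $P$. So $e_{j\ell}$ is the intersection number on $S'$ of $\Gamma_\ell$ with the strict transform of the horizontal part of $G_j$. This is zero for $j\ne\ell$, and a positive multiple of $\Gamma_\ell^2$ for $j=\ell$.

Let $d$ be the degree of $\Gamma_\ell\to\mathbb P^1$. This map is \'etale outside $C$ and has ramification indices $1$ or $\ell$, so
\[
\deg(K_{\Gamma_\ell}+\Sigma_\ell)=d\deg(K_{\mathbb P^1}+C).
\]
The divisor $K_{S'}+D'$ is the pull-back of $K_{\mathbb P^1}+C+\omega$. Adjunction now gives $\Gamma_\ell^2=-d\deg\omega<0$.
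\end{proof}

\begin{proof}[Proof of Theorem \ref{mainex}]
\emph{Step 1: The model.} Put $X=S_K$ and $\KX_0=S\otimes_kK^\circ$. Let $\theta$ be the semipositive form defined by the constant model of $L$. Let $x_0\in\Xan$ be the point given by the special fiber $S$ of $\KX_0$.

For each $i$ in turn, blow up the intersection of the strict transforms of $S$ and of $D_i\otimes_kK^\circ$. The result is a projective SNC-model $\KX$. It is toroidal over $\KX_0$, and the strict transform of $S$ meets no horizontal boundary component. So if the numbers $-\log|D_i|(x)$, computed with local equations, are small, then $p_\KX(x)$ is the monomial point with these weights along the $D_i$.

\emph{Step 2: The measure.} Put $\psi_j=\frac1m\log\|s\|\le0$, where $s\in H^0(S,L^{\otimes m})$ has divisor $mG_j$. Then $\psi_j(x_0)=0$, and $M_j=\sup_{\Delta_\KX}|\psi_j|$ is finite. Choose $\lambda_j>0$ with $\sum\lambda_j=1$ and $\sum\lambda_jM_j<\infty$. Put
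\[
\psi=\sum_j\lambda_j\max(\psi_j,-M_j),\qquad u=\psi\circ p_\KX,\qquad\varphi=P_\theta(u).
\]
The functions $\psi$ and $\varphi$ belong to $\mathcal P$. By \eqref{retraction} and Lemma \ref{agree}, every $\chi\in\mathcal P$ satisfies $\chi\le\chi\circ p_\KX$. It follows that $\psi\le\varphi\le0$, so $\varphi(x_0)=0$. It also follows that $P_\theta(u+f)=\varphi$ for every continuous $f\ge0$ which vanishes on $\Delta_\KX$. By orthogonality, $\mu=\MA(\varphi)$ is supported on $\Delta_\KX$.

\emph{Step 3: The torsion curves.} Let $y_\ell\in\Xan$ be the image of the Gauss point of the constant curve $(\Gamma_\ell)_K$. We claim that $\varphi(y_\ell)<0$.

For $P\in\Sigma_\ell$ and $\tau>0$, let $y_{P,\tau}$ be the image of the Gauss point of the disc with center $P$ and radius $e^{-\tau}$. Fix $\tau$ so small that Step~1 applies to all these points. Then
\[
u(y_{P,\tau})=-\tau\sum_j\lambda_jv_P(G_j).
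\]
Let $\chi=\frac1m\log\|s\|+c\le u$, with $s\in H^0(X,L^{\otimes m})$ and $\chi(y_\ell)>-\infty$. After scaling, the restriction of $s$ to the curve reduces to a non-zero section $\tilde s$ of $L^{\otimes m}|_{\Gamma_\ell}$. Its power series expansion at $P$ shows that
\[
\chi(y_{P,\tau})\ge\chi(y_\ell)-\tau\ord_P(\tilde s)/m.
\]
We sum over $P$ and use $\sum_P\ord_P(\tilde s)\le m\deg(L|_{\Gamma_\ell})$. With Lemma \ref{torsion}, this gives
\[
\#\Sigma_\ell\cdot\chi(y_\ell)\le\tau\sum_j\lambda_je_{j\ell}=\tau\lambda_\ell e_{\ell\ell}<0.
\]
The bound is independent of $\chi$, which proves the claim.

\emph{Step 4: Conclusion.} Let $\KX'$ be an SNC-model dominating $\KX$. The morphism $\KX'\to\KX_0$ is an isomorphism over a neighborhood of the generic point of $S$. For all but finitely many $\ell$, this neighborhood contains the reduction of $y_\ell$, which is a generic point of $T_\ell$. For such $\ell$ we have $p_{\KX'}(y_\ell)=x_0$, and hence
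\[
\varphi(y_\ell)<0=\varphi(p_{\KX'}(y_\ell)).\qedhere
\]
\end{proof}

\end{document}
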